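\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\ee{\varepsilon}
\def\ff{\varphi}
\def\ii{\mathrm i}
\def\ba{\mathbf a}
\def\bh{\mathbf h}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title[Singularities of semicircular distributions]
{On the singularities of matrix-valued semicircular distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The asymptotic eigenvalue distribution of a Gaussian block matrix is
given by a matrix-valued quadratic equation. Its behaviour near zero
governs the capacity of the corresponding MIMO channel at high SNR. We
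determine all power laws which this equation can produce, with no
assumption on mean or covariance. Either a punctured
$\ee$-neighbourhood of a given point has no mass, or its mass is
asymptotic to $c\,\ee^{12/k}$ for an integer $k\ge8$, and every such $k$
occurs. The same holds for all rational functions in free semicircular
variables, and we obtain the exact set of Novikov--Shubin invariants
over free groups. For mean zero we show that $k=6(\ell+1)$ at the
origin, where $\ell$ is a Loewy length. For a polynomial of degree $d$
we show that $k\le12d$, which gives the optimal H\"older exponent $1/d$
for its distribution function.
\end{abstract}

\maketitle

\section{Introduction}

At high signal-to-noise ratio (SNR), the capacity of a multiple-input
multiple-output (MIMO) system is sensitive to the small singular values
of the channel matrix \cite{LTV}. For channels with intersymbol
interference this matrix consists of large correlated Gaussian blocks.
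Rashidi Far, Oraby, Bryc and Speicher \cite{ROBS} described the limit of
such matrices by operator-valued free probability. If we also allow a
line-of-sight component, the limit has the form
\begin{equation}\label{eq:pencil}
H=A_0+A_1s_1+\dots+A_rs_r ,
\end{equation}
with complex matrices $A_j$ and free standard semicircular variables
$s_j$. We call such an $H$ a \emph{pencil}. The distribution of $HH^*$
is found from a quadratic matrix equation, which is solved numerically
in \cite{ROBS,HFS}. This leaves the question of what the distribution
looks like at the points where the equation degenerates. By
linearization, the question includes the local behaviour of the
distribution of every polynomial in $s_1,\dots,s_r$.

Shlyakhtenko and Skoufranis \cite{SS} proved that there is always a
power law with a rational exponent, following Sauer's theorem \cite{Sa}
for free groups. Their method does not say which rational numbers
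appear, and Mai and Speicher \cite{MS} point to this lack of control as
an obstacle in applications. The exponents are known in several special
situations. Under a flatness condition on the covariance, Ajanki, Alt,
Erd\H os and Kr\"uger \cite{AjEK,AEK} showed that a bounded solution has
only square root edges and cubic root cusps. Without flatness the
density can blow up. For $A_0=0$, the blow-up at the origin was
determined by Kr\"uger and Renfrew \cite{KR} for independent blocks (see
also Kolupaiev \cite{Ko}), and by Kargin \cite{Ka2} for $r=2$. Kargin
\cite{Ka1} also characterized the centered pencils without blow-up.
Fronk, Kr\"uger and Nemish \cite{FKN} treated the extreme edges of
quadratic polynomials. For general polynomials, Banna and Mai \cite{BM}
proved H\"older continuity of the distribution function, with an
exponent that is exponentially small in the degree.

In this paper we give the complete list of exponents, for arbitrary
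pencils and for all matrices of rational functions in the $s_j$. We also
compute the exponent at the origin for every centered pencil, which
covers all block channels of \cite{ROBS}, and we give a sharp bound for
polynomials. These results are Theorems \ref{thm:main},
\ref{thm:centered} and \ref{thm:length} in Section \ref{sec:statements}.
In Section \ref{sec:sa} we reduce Theorem \ref{thm:main} to a statement
on selfadjoint pencils, Theorem \ref{thm:sa}. Section \ref{sec:results}
contains examples and consequences. Appendix I collects the tools,
Appendix II proves Theorem \ref{thm:sa}, and Appendix III proves
Theorems \ref{thm:centered} and \ref{thm:length}.

\section{The distribution of $HH^*$ near zero}\label{sec:statements}

Let $\cD$ be the division ring of rational functions in
$s_1,\dots,s_r$, regarded as possibly unbounded operators, and let $\Tr$
be the unnormalized trace on matrices over their von Neumann algebra
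(see Appendix I). For a matrix $H$ over $\cD$, not necessarily square,
put
$$F_H(\ee)=\Tr 1_{(0,\ee]}(|H|).$$
We say that $H$ \emph{has a gap} if $F_H(\ee)=0$ for small $\ee$, and
that $H$ is \emph{of type $k$} if
$$F_H(\ee)\sim c\,\ee^{12/k}\qquad(\ee\searrow0)$$
for some $c>0$. To study a selfadjoint $P$ near a real point $x_0$, one
takes $H=P-x_0$.

\subsection{The general case}

\begin{theorem}\label{thm:main}
Every matrix over $\cD$ either has a gap or is of type $k$ for an
integer $k\ge8$. Every integer $k\ge8$ is the type of a selfadjoint
pencil.
\end{theorem}

A square root edge has $k=8$, a cubic root cusp has $k=9$, and a point
of positive finite density has $k=12$. The density is unbounded exactly
when $k>12$.

\subsection{Centered block matrices}

Let now $A_0=0$. We call the pencil $\sum_jA_js_j$ \emph{balanced} if
$\sum_jA_jA_j^*$ and $\sum_jA_j^*A_j$ are nonzero multiples of identity
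matrices. The empty pencils of sizes $0\times1$ and $1\times0$, which
account for zero columns and zero rows, also count as balanced.

A \emph{normal form} of $H$ is a block upper triangular pencil $PHQ$,
with $P,Q$ invertible complex matrices, whose diagonal blocks are
balanced and ordered as follows: first the wide blocks (more columns
than rows), then the square ones, then the tall ones. Normal forms
always exist, see Section \ref{sec:centered}. Let $\ell(H)$ be the least
number of square diagonal blocks in a normal form. This is the Loewy
length of the square part of $H$, viewed as a semistable representation
of the Kronecker quiver.

\begin{theorem}\label{thm:centered}
Let $H$ be a pencil with $A_0=0$ and put $\ell=\ell(H)$. If $\ell=0$,
then $H$ has a gap. Otherwise $H$ is of type $6(\ell+1)$, that is,
$F_H(\ee)\sim c\,\ee^{2/(\ell+1)}$.
\end{theorem}

The exponents in \cite{KR} and \cite{Ka2} have this form, with $\ell$
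the number of elements of a longest chain and the size of a largest
Jordan block, respectively.

\subsection{Polynomials}

Let $H$ be a square matrix of polynomials in the $s_j$, with trivial
kernel. By Cohn's theory \cite[Section 3.2]{Co}, all factorizations of
$H$ into irreducible square polynomial matrices have the same number
$L(H)$ of factors. This number does not change if we pass to $H\oplus1$
or multiply by units, that is, by polynomial matrices with polynomial
inverse. For a scalar polynomial it is at most the degree.

\begin{theorem}\label{thm:length}
If such an $H$ is of type $k$, then $k\le12L(H)$. If $H$ is an
$n\times n$ pencil, then $k\le12n$.
\end{theorem}

Equality holds for $s_1^d$, and for the bidiagonal pencil with $s_1$ on
the diagonal and $-1$ above it.

\section{Inverses of selfadjoint pencils}\label{sec:sa}

\subsection{The growth exponent}

It is easier to work with the large singular values of an inverse. For a
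matrix $Y$ over $\cD$ put
$$N(Y)=\Tr\frac{|Y|^2}{1+|Y|^2}.$$
If $Y\ne0$, then $N(\ee Y)\sim c\,\ee^{1/\kappa(Y)}$ with $c>0$ and a
rational number $\kappa(Y)\ge1/2$ (Lemma \ref{lem:kappa}). We put
$\kappa(0)=-\infty$.

\begin{theorem}\label{thm:sa}
Let $T$ be a square pencil which is invertible over $\cD$, let $u,w$ be
complex matrices, and put
\begin{equation}\label{eq:S}
S=\begin{bmatrix}0&T\\T^*&0\end{bmatrix},\qquad
v=\begin{bmatrix}w&0\\0&u\end{bmatrix}.
\end{equation}
Then $v^*S^{-1}v$ is bounded, or $12\,\kappa(v^*S^{-1}v)$ is an integer
which is at least $8$.
\end{theorem}

The proof is in Appendix II. The number $12$ arises there as follows. We
replace the spectral parameter by a matrix, chosen as large as possible
under the condition that the resolvent sees only a small mass $m$ of the
spectrum. The Fock space expansion of this resolvent then decays at
certain rates $\delta_i$, and we show that only the rates $1$,
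$m^{1/3}$, $m^{1/2}$ and $m$ are possible. To leading order the
resolvent depends on $m$ only through $m^{1/2}$ and the
$\delta_i^{1/2}$, hence only through $m^{1/12}$.

\subsection{Proof of Theorem \ref{thm:main}}

Let $H\neq0$, and let $H=H_1H_2$ be a rank factorization over $\cD$. The
Moore--Penrose inverse
$$Y=H_2^*(H_2H_2^*)^{-1}(H_1^*H_1)^{-1}H_1^*$$
of $H$ is again a matrix over $\cD$. It is bounded if and only if $H$
has a gap. By linearization $Y=u^*T^{-1}w$ for an invertible pencil $T$,
and with \eqref{eq:S} we have
$v^*S^{-1}v=\left[\begin{smallmatrix}0&Y^*\\Y&0\end{smallmatrix}\right]$.
If there is no gap, Theorem \ref{thm:sa} therefore gives an integer
$k\ge8$ with
$$\int_{(0,\infty)}\frac{\ee^2}{\ee^2+t^2}\,dF_H(t)=N(\ee Y)
\sim c\,\ee^{12/k}.$$
Since $12/k<2$, Karamata's Tauberian theorem for Stieltjes transforms
\cite[Section 1.7]{BGT} yields $F_H(\ee)\sim c'\ee^{12/k}$. Examples for
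all $k\ge8$ are given in Section \ref{sec:examples}. \qed

\section{Results and Discussion}\label{sec:results}

\subsection{Example: all types occur}\label{sec:examples}

Let $t$ be a bounded operator with trivial kernel and put
$y=N(\ee t^{-1})$. By its definition \cite{VDN}, the $S$-transform of
$t^*t$ takes at $y-1$ the value $y/((1-y)\ee^2)$, which is of order
$y^{1-2\kappa(t^{-1})}$. The $S$-transform is multiplicative. Hence
$\kappa(t^{-1})-\frac12$ is additive under products of $*$-free
elements.

For $t=s_1-2$ this quantity is $1/6$. For $t=c-1$, with $c$ circular,
Eq.~\eqref{eq:mde} gives $N(\ee t^{-1})=\ee u$, where $u>0$ solves
$u(\ee+u)^2=\ee$. So the quantity is $1/4$. Take $*$-free elements
$t_1,\dots,t_{p+q}$, of which $p$ are of the first kind and $q$ of the
second. Let $T$ have the $t_i$ on the diagonal and $-1$ directly above
it. The nonzero entries of $T^{-1}$ are the products
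$t_i^{-1}\cdots t_j^{-1}$. Thus the selfadjoint pencil $S$ in
\eqref{eq:S} is of type $6+2p+3q$, and these numbers exhaust the
integers $k\ge8$.

\subsection{Capacity at high SNR}

For white input and SNR equal to $\sigma$, the asymptotic mutual
information of the channel \eqref{eq:pencil}, divided by the block size,
is $\Tr\log(1+\sigma H^*H)$. If $H$ is of type $k$, this equals
$$F_H(\infty)\log\sigma+\int\log t^2\,dF_H(t)+(c+o(1))\,\sigma^{-6/k}$$
with $c>0$, because the remainder is
$\int\log(1+\sigma^{-1}t^{-2})\,dF_H(t)$. For a centered channel the
usual affine approximation in $\log\sigma$ thus has an error of order
$\sigma^{-1/(\ell+1)}$.

Consider the channel with intersymbol interference from \cite{ROBS}. It
is the $K\times(K+L-1)$ Toeplitz matrix with $*$-free circular taps
$c_1,\dots,c_L$, and we assume $L\ge2$. Its coefficients map every
nonzero space of row vectors to a space of larger dimension. So a normal
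form has only wide blocks, and there is a gap. If we keep only the first
$K$ columns, the matrix becomes $c_1+c_2Z+\dots+c_LZ^{L-1}$, with $Z$ a
nilpotent Jordan block of size $K$. The invariant subspaces of $Z$ form
a single chain, so now $\ell=K$. The error grows from $\sigma^{-1}$ to
$\sigma^{-1/(K+1)}$.

\subsection{Densities of polynomials}

The Cauchy transform of a selfadjoint polynomial matrix is algebraic
\cite{SS}. Its distribution therefore consists of finitely many atoms
and a density $f$, which is analytic outside a finite set and has
one-sided Puiseux expansions everywhere. We may thus differentiate in
Theorems \ref{thm:main} and \ref{thm:length}.

\begin{corollary}
For every real $x_0$, the sum $f(x_0+\ee)+f(x_0-\ee)$ vanishes for small
$\ee$ or is asymptotic to $c\,\ee^{12/k-1}$ with an integer $k\ge8$. For
a scalar selfadjoint polynomial $p$ of degree $d\ge1$, the distribution
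function is H\"older continuous of order $1/d$, and $f$ is bounded near
every $x_0$ for which $p-x_0$ is irreducible.
\end{corollary}

The order $1/d$ is optimal, as $s_1^d$ shows. We do not determine the
constant $c$, nor the exponent on the lighter side of $x_0$ when the two
sides differ. For $A_0\neq0$ we have no closed formula for $k$.

\subsection{Novikov--Shubin invariants}

For a matrix $H$ over a group ring, $F_H$ is defined in the same way.
The exponent of $F_H$ at zero is the Novikov--Shubin invariant of $H$,
and one writes $\infty^+$ in the case of a gap.

\begin{corollary}
The Novikov--Shubin invariant of a matrix over the complex group ring of
a virtually free group lies in $\{12/k: k=8,9,\dots\}\cup\{\infty^+\}$.
All these values occur over the integral group ring of the free group of
rank two.
\end{corollary}

\begin{proof}
Restriction to a subgroup of finite index multiplies $F_H$ by a
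constant, so it suffices to treat free groups of finite rank. Three
$2\times2$ matrices $Z_1,Z_2,Z_3$ with $*$-free circular entries are
$*$-free circular elements, free from $M_2(\CC)$ \cite{VDN}. The range
projections $P_i$ of their first columns lie in $M_2(\cD)$ and have
normalized trace $1/2$. They are free, because multiplying the $Z_i$
from the left by free Haar unitaries does not change the joint
distribution. So the symmetries $2P_i-1$ generate $\ZZ_2*\ZZ_2*\ZZ_2$
with its canonical trace. This group contains all free groups of finite
rank, and Theorem \ref{thm:main} applies.

For the converse we use the products of Section \ref{sec:examples},
with free generators $u_j$. The element $\sum_{j=1}^5(u_j+u_j^{-1})-6$
has a square root edge at zero \cite{Ke} and replaces $s_1-2$. The
element $t=u_1+\dots+u_4-2$ replaces $c-1$. Indeed, its selfadjoint
version \eqref{eq:S} is the adjacency operator of the $5$-regular tree
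with edge weights $1,1,1,1,-2$. The usual recursion on this tree gives
$N(\ee t^{-1})=\ee/(y+1/y)$, where $y>0$ solves
$y=\ee+3/y+4/(\ee+4/y)$. Hence $y\sim(12/\ee)^{1/3}$ and
$\kappa(t^{-1})=3/4$.
\end{proof}

\section{Appendix I: Prerequisites}

\subsection{Notations}

Let $\tau$ be the trace on the von Neumann algebra of the $s_j$. On
matrices over it we use $E=\mathrm{id}\otimes\tau$, the trace $\Tr$
obtained by composing $E$ with the unnormalized matrix trace, and
$\|X\|_2^2=\Tr X^*X$. The set $\cD$ consists of the entries of inverses
of polynomial matrices, taken in the $*$-algebra of affiliated
operators. It is closed under adjoints, and it is a division ring,
isomorphic to the free field \cite[Theorems 1.1 and 1.2]{MSY}. Every
matrix over $\cD$ can be written as $u^*T^{-1}w$ with an invertible
pencil $T$ and complex matrices $u,w$.

Throughout, $m$ is a small positive parameter, and $O(\cdot)$,
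$o(\cdot)$ refer to $m\to0$. For positive matrices, $P\approx Q$ means
$cQ\le P\le c^{-1}Q$ with $c>0$ independent of $m$. A \emph{Puiseux
series} is a convergent Laurent series in some $m^{1/q}$ with finitely
many negative powers. Every semialgebraic function of $m$ is of this
form near $0$. In particular, it converges if it is bounded, and its
modulus is comparable to a power of $m$ if it is not zero. We write
$D=m\,d/dm$. Sums over $j$ run from $1$ to $r$.

\subsection{The quadratic equation}

Let $S=A_0+\sum A_js_j$ be a selfadjoint pencil and
$\eta(X)=\sum A_jXA_j$. For a positive definite matrix $x$ put
$R=(\ii x-S)^{-1}$ and $G=E[R]$. By \cite{HFS}, $G$ is the only solution
with negative definite imaginary part of
\begin{equation}\label{eq:mde}
G^{-1}+A_0+\eta(G)=\ii x .
\end{equation}
It is therefore a semialgebraic function of $x$ and the $A_j$. Put
$$V=V(x)=-\Im G=E[R^*xR]=E[RxR^*],\qquad W=W(x)=\Im G^{-1}=x+\eta(V),$$
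and $B_j=A_jG$. Then $V=G^*WG=GWG^*$, and hence
\begin{equation}\label{eq:gram}
V=G^*xG+\sum B_j^*VB_j,\qquad W=x+\sum B_jWB_j^* .
\end{equation}
These identities also hold with $G^*$ in place of $G$. In the language
of linear systems \cite{Mo}, $V$ and $W$ are the two Gramians. If $S$ is
invertible, then
\begin{equation}\label{eq:mass}
\Tr(xV)=\|x^{1/2}Rx^{1/2}\|_2^2=N(x^{1/2}S^{-1}x^{1/2}).
\end{equation}
The resolvent identity and the bound $\|x^{1/2}Rx^{1/2}\|\le1$ show that
\begin{equation}\label{eq:harnack}
x\approx x'\quad\Longrightarrow\quad V(x)\approx V(x')
\ \text{ and }\ W(x)\approx W(x').
\end{equation}

We realize $s_j=l_j+l_j^*$ on the full Fock space, whose orthonormal
basis $e_\omega$ is indexed by words. For $\omega=j_1\cdots j_p$ we
write $B_\omega=B_{j_1}\cdots B_{j_p}$. The factorization in the next
proof is a standard device, see \cite{Ha,Le}.

\begin{lemma}\label{lem:fock}
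Let $A_j$ be arbitrary square matrices, let $G$ be invertible, and
suppose that $B_j=A_jG$ satisfy $\sum_\omega\|B_\omega\|_2^2<\infty$.
Then $X=G^{-1}+\sum A_jGA_j-\sum A_js_j$ has a bounded inverse, and
$X^{-1}(\xi\otimes e_\emptyset)=\sum_\omega GB_\omega\xi\otimes e_\omega$.
\end{lemma}

\begin{proof}
We have $XG=(1-\sum B_jl_j^*)(1-\sum B_jl_j)$. The $p$-th powers of both
sums have squared norm at most $\sum_{|\omega|=p}\|B_\omega\|_2^2$,
which tends to zero. So both Neumann series converge.
\end{proof}

By \eqref{eq:gram}, the lemma applies to $R$ and to $R^*$.

\subsection{Growth exponents}

We use the generalized singular numbers $\mu_t(Y)$ of \cite{FK}. They
satisfy $\mu_{t+t'}(Y+Y')\le\mu_t(Y)+\mu_{t'}(Y')$ and
$\mu_{t+t'}(YY')\le\mu_t(Y)\mu_{t'}(Y')$, and
$N(Y)=\int_0^\infty\mu_t^2/(1+\mu_t^2)\,dt$. Consequently
$N(Y+Y')\le4N(Y)+4N(Y')$, and bounded factors increase $N$ at most by a
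constant factor. In particular, $N(Y)$ is comparable to
$\sum_{i,k}N(Y_{ik})$, with constants depending only on the size of $Y$.

\begin{lemma}\label{lem:kappa}
For a matrix $Y\ne0$ over $\cD$ we have
$N(\ee Y)\sim c\,\ee^{1/\kappa(Y)}$ with $c>0$ and a rational
$\kappa(Y)\ge1/2$. Thus $N(m^aY)=O(m)$ if and only if $\kappa(Y)\le a$.
Moreover $\kappa(Y+Y')\le\max(\kappa(Y),\kappa(Y'))$, so $\kappa$ takes
finitely many values on a finite-dimensional space.
\end{lemma}

\begin{proof}
By \eqref{eq:S} we may assume $Y=v^*S^{-1}v$. By continuity in measure,
$N(\ee Y)$ is the limit of \eqref{eq:mass} for $x=\ee vv^*+\theta$ and
$\theta\searrow0$. So it is semialgebraic in $\ee$. It tends to zero and
is at least $c\,\ee^2$. The rest follows from the remarks above.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $X,X'$ be bounded matrices over $\cD$ which depend on $m$ and are
invertible over $\cD$. Suppose that $R=(\ii-X)^{-1}$ and
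$R'=(\ii-X')^{-1}$ exist as bounded operators, with $\|R\|_2^2=O(m)$ and
$\|R-R'\|_2^2=o(m)$. If an entry of $X'^{-1}-X^{-1}$ equals
$\zeta m^{\kappa(y)}y$ for fixed $\zeta\in\CC$ and $0\ne y\in\cD$, then
$\zeta=0$.
\end{lemma}

\begin{proof}
We have $\Delta:=X'^{-1}-X^{-1}=(1-\ii R)^{-1}(R-R')(1-\ii R')^{-1}$.
Off a projection of trace $4\|R\|_2^2$ the operator $R$ has norm at most
$1/2$, and likewise for $R'$. Hence
$\mu_{t+Cm}(\Delta)\le4\mu_t(R-R')$ with a constant $C$. For each fixed
$\theta>0$ this gives $N(\theta\Delta)\le Cm+o(m)$. The given entry
shows $N(\theta\Delta)\ge(c+o(1))(\theta|\zeta|)^{1/\kappa(y)}m$. Since
$\theta$ is arbitrary, $\zeta=0$.
\end{proof}

\subsection{Slowly varying matrices}

\begin{lemma}\label{lem:split}
Let $P_1,P_2$ be positive definite Puiseux matrices with
$P_i(2m)\approx P_i(m)$. Then there is a constant invertible $g$ such
that each $g^{-1}P_i\,g^{*-1}$ is comparable, in the sense of $\approx$,
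to a diagonal matrix of rational powers of $m$.
\end{lemma}

\begin{proof}
Let $P$ be one of the two matrices. For a Puiseux vector
$\xi=\sum_a\xi_am^a$ define $p(\xi)$ by $\xi^*P\xi\approx m^{2p(\xi)}$.
The vector space $\{p\ge c\}$ contains all series of sufficiently high
order and is invariant under $m\mapsto2m$. The numbers $2^a$ are
distinct, so this space contains each term $\xi_am^a$ of each of its
elements. Therefore $p(\xi)=\min_a(a+p(\xi_a))$.

On constant vectors $p$ defines a filtration, and two filtrations have a
common adapted basis $e_i$. In this basis
$\xi^*P\xi\approx\sum_i|\xi_i|^2m^{2p(e_i)}$ for every Puiseux vector
$\xi$. Apply this to semialgebraically chosen vectors which maximize and
minimize the ratio of the two sides.
\end{proof}

\section{Appendix II: Proof of Theorem \ref{thm:sa}}

Let $S$ have size $n$, assume $v^*S^{-1}v\neq0$, and put
$\kappa=\kappa(v^*S^{-1}v)$.

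\subsection{A maximal spectral parameter}\label{sec:weights}

We rescale the coordinates by different powers of $m$. Such rescalings
are used in \cite{KR,Ka2}, and related weight filtrations appear in
\cite{HKKP}. Here the powers are chosen by an extremal problem for
$S^{-1}$.

A \emph{weight} is a matrix $x=g\,m^{2\ba}g^*$, where
$\ba=\diag(a_1,\dots,a_n)$ is rational and $g$ is constant, invertible
and block diagonal with respect to \eqref{eq:S}. Then $V(x)$ and $W(x)$
are block diagonal too, because conjugation by $1\oplus-1$ turns $R$
into $-R^*$. We call $x$ \emph{admissible} if
$$\Tr(xV(x))=O(m)\qquad\text{and}\qquad m^\kappa vv^*\le Cx
\ \text{ for some constant }C.$$
Let $g_i$ be the columns of $g$. By \eqref{eq:mass} and Lemma
\ref{lem:kappa}, admissibility means that
\begin{equation}\label{eq:lp}
a_i+a_k\ge\kappa(g_i^*S^{-1}g_k)\ \text{ for all }i,k,\qquad
a_i\le\kappa/2\ \text{ if row $i$ of $g^{-1}v$ is nonzero}.
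\end{equation}
Admissible weights exist. Let some of the $g_i$ form a basis of the
range of $v$, give them $a_i=\kappa/2$, and take the other $a_i$ large.

As $g$ varies, only finitely many systems \eqref{eq:lp} arise, and they
have rational data. An invertible matrix over $\cD$ has nonzero entries
along some permutation, so \eqref{eq:lp} implies $\sum a_i\ge n/4$. By
linear programming there is an admissible $x$ with \emph{minimal}
$\sum a_i$. We fix it. By \eqref{eq:harnack}, we may replace it by any
weight $x'\approx x$. Passing to $g^{-1}Sg^{*-1}$ and $g^{-1}v$, we may
also assume $g=1$ after each such replacement.

From now on $R,G,V,W,B_j$ belong to the pencil
$\tilde S=m^{-\ba}Sm^{-\ba}$, with coefficients $\tilde A_j$, and to the
spectral parameter $\ii$. Thus $R=(\ii-\tilde S)^{-1}$.

\begin{lemma}
We can arrange that
\begin{equation}\label{eq:VW}
V\approx m,\qquad W\approx\delta^{-1},\qquad
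\delta=\diag(m^{d_1},\dots,m^{d_n}),\qquad 0\le d_i\le1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:harnack}, Lemma \ref{lem:split} applies to each half of $x$
and $V(x)^{-1}$. So we may assume $V\approx\diag(m^{p_i})$, and
$p_i\ge1$ by admissibility. Suppose $p_1>1$. The first row and the first
column of $R$ have squared $2$-norm $V_{11}$. For small rational
$\theta>0$ and $\Lambda=\diag(m^{-\theta},1,\dots,1)$ we thus have
$\|\Lambda R\Lambda\|_2^2=O(m)$. With
$S'=\Lambda^{-1}\tilde S\Lambda^{-1}$ we have
$\Lambda R\Lambda=(\ii\Lambda^{-2}-S')^{-1}$, and the resolvent identity
gives $\|(\ii-S')^{-1}\|_2\le2\|\Lambda R\Lambda\|_2$. So $a_1$ can be
lowered by $\theta$, contrary to minimality.

Hence $V(x)\approx mx^{-1}$. This relation persists when we apply Lemma
\ref{lem:split} again, now to $x$ and $W(x)$. Finally $W\ge1$ gives
$d_i\ge0$. Writing $G=V^{1/2}(X-\ii)V^{1/2}$ with $X=X^*$, we get
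$V^{1/2}WV^{1/2}=(1+X^2)^{-1}\le1$, so $d_i\le1$.
\end{proof}

Some entry $(S^{-1})_{ik}$, for which rows $i$ and $k$ of $v$ are
nonzero, has growth exponent at least $\kappa$. By \eqref{eq:lp}, every
such entry satisfies
\begin{equation}\label{eq:tight}
\kappa\bigl((S^{-1})_{ik}\bigr)=a_i+a_k=\kappa .
\end{equation}

The indices with $d_i=d$ form the \emph{class} $d$, and $X_{[d]}$
denotes the corresponding principal submatrix of $X$. Let $I$ be the
class $0$ and $J$ its complement. We also use the diagonal matrices
$$\lambda=(m\delta)^{1/2},\qquad \rho=(m\delta^{-1})^{1/2},\qquad
\text{so that}\quad\lambda\rho=m,\quad\lambda=\rho\delta .$$

\subsection{The limit pencil}

By \eqref{eq:VW} and $V=G^*WG=GWG^*$, we have
$G^*G\approx GG^*\approx\lambda^2$. Also $\tilde A_jV\tilde A_j\le W$
for $j\ge1$. Therefore
\begin{equation}\label{eq:entries}
G_{ik}=O(\min(\lambda_i,\lambda_k)),\qquad
mX_{ik}=O(\min(\rho_i,\rho_k))\quad\text{for }
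X=G^{-1},\tilde A_1,\dots,\tilde A_r .
\end{equation}
Put $\hat G=\lambda^{-1/2}G\lambda^{-1/2}$ and
$$\hat S=\lambda^{1/2}\tilde S\lambda^{1/2}=m^{-\bh}Sm^{-\bh},\qquad
h_i=a_i-\tfrac14(1+d_i).$$
Then $\hat G$ solves \eqref{eq:mde} for $\hat S$ and $x=\lambda$. By
\eqref{eq:entries}, the $(i,k)$ entries of $\hat G$, $\hat G^{-1}$ and
$\hat A_1,\dots,\hat A_r$ are
\begin{equation}\label{eq:offdiag}
O(m^{|d_i-d_k|/4}),
\end{equation}
and by \eqref{eq:mde} so are those of $\hat A_0$. Thus $\hat S$
converges to a pencil $S^0$ and $\hat G$ converges to an invertible
$G^0$. Both are direct sums over the classes, and $G^0$ solves
\eqref{eq:mde} for $S^0$ and $x=0$.

Give row $i$ the \emph{level} $h_i$ and column $k$ the level $-h_k$.
Since $\hat S$ converges, $S_{ik}=0$ unless the level of the row is at
most that of the column. The pencil $S^0$ consists of those entries of
$S$ for which the two levels agree.

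\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item There are equally many rows and columns of each level. So $S$ is
block triangular, with invertible block diagonal part $S^0$.
\item $N\bigl(\lambda^{1/2}(S^0)^{-1}\lambda^{1/2}\bigr)=O(m)$.
\item $S_{II}$ has a bounded inverse.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For an odd function $f$, the matrix $Z=f(\bh)$ anticommutes with all
coefficients of $S^0$. Multiply the equation for $G^0$ by $G^0Z+ZG^0$
and take the trace. The terms containing $A^0_0$ and $A^0_j$ cancel, and
$2\Tr Z=0$ remains. So the spectrum of $\bh$ is symmetric, with
multiplicities.

(2) By (1), the nonzero entries of $(S^0)^{-1}$ are entries
$(S^{-1})_{ik}$ with $h_i+h_k=0$. For these,
$(\lambda_i\lambda_k)^{1/2}=m^{a_i+a_k}$. Now use \eqref{eq:lp}.

(3) By \eqref{eq:gram}, $\sum_\omega B_\omega B_\omega^*=W$, so
$\sum_\omega\|(B_\omega)_{II}\|_2^2\le\Tr W_{II}=O(1)$. Since
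$\hat A_j\hat G=\lambda^{1/2}B_j\lambda^{-1/2}$, the matrix
$(B_\omega)_{II}$ converges to the corresponding word in the
$(A_j^0G^0)_{II}$. By Fatou's lemma and Lemma \ref{lem:fock}, $S^0_{II}$
has a bounded inverse. It is the block diagonal part of the triangular
pencil $S_{II}$.
\end{proof}

\subsection{The shape of the resolvent}

Let $\cO$ be the $*$-algebra of Puiseux matrices $X$ with
$X_{ik}=O(m^{|d_i-d_k|/2})$. Equivalently, both
$\delta^{1/2}X\delta^{-1/2}$ and $\delta^{-1/2}X\delta^{1/2}$ are
bounded.

A \emph{frame} is a Puiseux matrix $F=m^{-1/2}M$ such that $F^*VF=1$ and
$\delta^{1/2}M^{\pm1}\delta^{-1/2}$ are bounded. Note that $M^{\pm1}$
are bounded by \eqref{eq:VW}. Frames exist: order the indices by
increasing $d_i$ and take $M$ lower triangular. Given a frame, put
$$C=GF,\qquad\beta_j=F^{-1}B_jF,\qquad
\Theta=M^{-1}WM^{*-1}\approx\delta^{-1}.$$
From \eqref{eq:gram} and $G^*V^{-1}G=W^{-1}$ we get
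\begin{equation}\label{eq:frame}
C^*C+\sum\beta_j^*\beta_j=1,\qquad C^*C\approx\Theta^{-1}\approx\delta,
\qquad\Theta-\sum\beta_j\Theta\beta_j^*\approx1 .
\end{equation}

\begin{lemma}\label{lem:shape}
For every frame $F$ there is a unitary $U\in\cO$ with $U\to1$ such that,
in the frame $FU$,
\begin{equation}\label{eq:shape}
\beta_j=b_j+\ff_j,\qquad\ff_j=O(1)\,\delta^{1/2},\qquad
\nu:=\sum b_j^*\ff_j=\delta^{1/2}\,O(1)\,\delta^{1/2}.
\end{equation}
Here $O(1)$ stands for a bounded matrix. The $b_j$ are constant, they
are direct sums over the classes, and $\sum b_j^*b_j$ is the coordinate
projection $P_J$ onto $J$. The same holds, with other $U,b_j,\ff_j$, if
$G$ is replaced by $G^*$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fock}, the map
$\cR\colon\xi\mapsto R(F\xi\otimes e_\emptyset)$ equals
$\sum_\omega C\beta_\omega\otimes e_\omega$. It is an isometry. Since
$D\tilde S=-\ba\tilde S-\tilde S\ba$, we have
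$$DR=R\ba(1-\ii R)+(1-\ii R)\ba R .$$
Thus $\|DR\|_2=O(m^{1/2})$, and $D\cR$ is bounded. Write
$$D\cR=\cR K+\Pi,\qquad K=\cR^*D\cR=-K^*,\qquad\cR^*\Pi=0 .$$
Both $K$ and $\Pi$ are bounded. Put $\nabla C=DC-CK$ and
$\nabla\beta_j=D\beta_j+[K,\beta_j]$.

Decompose the Fock space according to the last letter of a word. Then
$\cR$ has the components $C$ and $\cR\beta_j$. Hence $\Pi$ has the
components $\nabla C$ and $\Pi\beta_j+\cR\nabla\beta_j$. Computing
$\cR^*\Pi$ and $\Pi^*\Pi$ from the components, we obtain
\begin{gather}
C^*\nabla C+\sum\beta_j^*\nabla\beta_j=0,\label{eq:orth}\\
(\nabla C)^*\nabla C+\sum(\nabla\beta_j)^*\nabla\beta_j
=\Pi^*\Pi-\sum\beta_j^*\Pi^*\Pi\beta_j .\label{eq:energy}
\end{gather}
Eq.~\eqref{eq:orth} prescribes $K-\sum\beta_j^*K\beta_j$, and this
linear map is invertible. So $K$ is a Puiseux matrix. Multiply
\eqref{eq:energy} by $\Theta$ and take the trace. The right side is
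bounded by \eqref{eq:frame}, so
\begin{equation}\label{eq:nabla}
\nabla C=O(1)\,\delta^{1/2},\qquad\nabla\beta_j=O(1)\,\delta^{1/2}.
\end{equation}
Since $C=O(1)\delta^{1/2}$, also $DC=O(1)\delta^{1/2}$. Hence
$CK\delta^{-1/2}$ is bounded. By $C^*C\approx\delta$ and $K^*=-K$, this
means $K\in\cO$.

Write $K=\sum_{a\ge0}K_am^a$. The matrix $K_0$ is skew-adjoint and a
direct sum over the classes. For $a>0$ the map $X\mapsto aX+[K_0,X]$ is
therefore invertible, and it preserves each block given by two classes.
So the equation $DU+KU=UK_0$ can be solved term by term with $U_0=1$,
and all terms lie in $\cO$. The series converges, as does every formal
solution at a singularity of the first kind \cite[Chapter 4]{CL}. From
$D(U^*U)+[K_0,U^*U]=0$ we get $U^*U=1$. In the frame $FU$ the matrix $K$
becomes the constant $K_0$, and we now work in this frame. Comparing
coefficients gives the following rule for $\nabla=D+[K_0,\cdot\,]$:
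\begin{equation}\label{eq:rule}
\text{on any block, $X\to0$ and $\nabla X=O(m^c)$ imply $X=O(m^c)$.}
\end{equation}

Let $b_j=\lim\beta_jP_J$ and $\ff_j=\beta_j-b_j$. By \eqref{eq:nabla},
$[K_0,b_j]=0$, so $\nabla\ff_j=\nabla\beta_j$. Then \eqref{eq:rule}
gives the bound for the columns of $\ff_j$ in $J$. For columns in $I$ it
is trivial. By \eqref{eq:frame}, $\sum b_j^*\beta_j\to P_J$. Thus
$\sum b_j^*b_j=P_J$ and $\nu\to0$. By \eqref{eq:orth},
$$\nabla\nu=-C^*\nabla C-\sum\ff_j^*\nabla\beta_j
=\delta^{1/2}O(1)\delta^{1/2},$$
and \eqref{eq:rule} gives the bound for $\nu$.

It remains to see that $b_j$ is a direct sum. Fix a class $d>0$. By
\eqref{eq:frame}, $\delta^{1/2}\beta_j\delta^{-1/2}$ is bounded. In the
rows of class $d$ the contribution of $\ff_j$ to this matrix tends to
zero. The contribution of an off-diagonal block of $b_j$ is a bounded
multiple of a nonzero power of $m$, so it also tends to zero. The last
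relation in \eqref{eq:frame} now shows that the positive definite matrix
$\Theta_0=\lim m^d\Theta_{[d]}$ satisfies
$\Theta_0=\sum b_{j[d]}\Theta_0b_{j[d]}^*$. Since
$\sum b_{j[d]}^*b_{j[d]}\le1$, taking traces gives
$\sum b_{j[d]}^*b_{j[d]}=1$. So the columns of class $d$ have no other
nonzero block.

The proof for $G^*$ is the same, with $R^*$ in place of $R$.
\end{proof}

We fix a frame $F$ in which \eqref{eq:shape} holds, and put
$\Gamma=F^{-1}G^{-1}F^{*-1}$. For the matrices $X$ in \eqref{eq:entries}
we have $F^{-1}XF^{*-1}=M^{-1}(mX)M^{*-1}$ and
$(M^{-1})_{ik}=O(\min(1,\rho_i/\rho_k))$. In particular
\begin{equation}\label{eq:Gamma}
\Gamma_{ik}=O(\min(\rho_i,\rho_k)).
\end{equation}

Consider a class $d>0$, and let $\delta_*,\lambda_*,\rho_*$ be the
values of $\delta,\lambda,\rho$ on it. In the block $[d]$ of
$M^{-1}(mX)M^{*-1}$, all terms involving another class are $o(\rho_*)$.
Let $M_0=\lim(M^{-1})_{[d]}$. It is invertible, being a diagonal block
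of an invertible block triangular matrix. Define
$$\Sigma=M_0S^0_{[d]}M_0^*=A_0'+\sum A_j's_j,\qquad
\cE(X)=X^{-1}+A_0'+\sum A_j'XA_j' .$$
Then $\Gamma_{[d]}/\rho_*$ converges to the invertible matrix
$\Gamma_0=M_0(G^0_{[d]})^{-1}M_0^*$. Similarly, since
$F^{-1}\tilde A_jF^{*-1}=\beta_j\Gamma$, the matrix
$(\beta_j\Gamma)_{[d]}/\rho_*$ converges to $A_j'$. Here
$\ff_j\Gamma=O(m^{1/2})=o(\rho_*)$. Altogether
\begin{equation}\label{eq:Sigma}
\cE(\Gamma_0^{-1})=0,\qquad A_j'=b_{j[d]}\Gamma_0,\qquad
\sum A_j'^2=\Gamma_0^*\Gamma_0,\qquad N(\lambda_*\Sigma^{-1})=O(m),
\end{equation}
where the last statement comes from Lemma \ref{lem:limit}(2).

\subsection{Only four classes occur}

First we show that an approximate solution of the quadratic equation
forces mass near zero.

\begin{lemma}\label{lem:test}
Let $\theta$ be a positive rational power of $m$ with
$\lambda_*=o(\theta)$. Suppose that $X$ converges to an invertible
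matrix, $\Im X=-\theta(1+o(1))$, and $\cE(X)=O(\lambda_*)$. Then
$N(\lambda_*\Sigma^{-1})\ge c\,\lambda_*\theta$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $G_1,V_1,W_1$ belong to $\Sigma$ and $x=\lambda_*$. If the claim
fails, then $V_1=o(\theta)$ by \eqref{eq:mass}, and so $W_1=o(\theta)$.
Put
$$V'=-\Im X,\qquad P_j=A_j'X,\qquad Q_j=A_j'G_1,\qquad
\Xi=(X^{-1}-G_1^{*-1})W_1^{-1}.$$
Since $\Im(\Xi W_1)\ge\Im X^{-1}\approx\theta$, we have
$\|\Xi\|_2\to\infty$. Subtracting the equations for $X$ and $G_1^*$, and
taking the imaginary part of $\cE(X)$, we find
$$\Xi W_1=e+\sum P_j\Xi W_1Q_j^*,\qquad
\sum P_j^*V'P_j=V'+e',\qquad e,e'=O(\lambda_*).$$
Also $\sum Q_jW_1Q_j^*=W_1-\lambda_*$. Expanding the squares gives
\begin{align*}
0&\le\sum\bigl\|V'^{1/2}(P_j\Xi-\Xi Q_j)W_1^{1/2}\bigr\|_2^2\\
&=\Tr(e'\Xi W_1\Xi^*)-\lambda_*\Tr(V'\Xi\Xi^*)+2\Re\Tr(V'e\,\Xi^*)
=-\lambda_*\theta\,\|\Xi\|_2^2\,(1+o(1)),
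\end{align*}
which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:four}
Every $d_i$ lies in $\{0,\frac13,\frac12,1\}$.
\end{lemma}

The values $\frac13$ and $\frac12$ correspond to the edge and the cusp
of \cite{AjEK,AEK}. Here all four values may be present at once.

\begin{proof}
We compare the expansions of $R$ and $R^*$. Since $G^*=G+2\ii V$,
replacing $G$ by $G^*$ turns $\beta_j$ into $\beta_j(1+2\ii\Gamma)$. The
matrix $1+2\ii\Gamma$ is unitary because $\Im\Gamma^{-1}=-1$, and it
lies in $\cO$ by \eqref{eq:Gamma}. Lemma \ref{lem:shape} for $G^*$ gives
a unitary $U\in\cO$ with $U\to1$ and
$$(b_j+\ff_j)U'=U(b_j^\sharp+\ff_j^\sharp),\qquad U'=(1+2\ii\Gamma)U,$$
where $b_j^\sharp,\ff_j^\sharp,\nu^\sharp$ are as in \eqref{eq:shape}.
Put
$$E_j=Ub_j^\sharp-b_jU'=\ff_jU'-U\ff_j^\sharp=O(1)\,\delta^{1/2}.$$
Using $b_j^*U=U'(b_j^{\sharp*}-E_j^*U)$, we get
$$\sum b_j^*E_j=\nu U'-U'\Bigl(\nu^\sharp-\sum E_j^*U\ff_j^\sharp\Bigr)
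=\delta^{1/2}O(1)\delta^{1/2}.$$

Now fix a class with $0<d<1$ and restrict all matrices to the block
$[d]$. There $U'=U+2\ii\rho_*(\Gamma_0+o(1))$, and $E_j\to0$ gives
$b_j^\sharp=b_j$. The last two estimates become
\begin{align}
[U,b_j]&=2\ii\rho_*\,(b_j\Gamma_0+o(1))+O(\delta_*^{1/2}),
\label{eq:first}\\
\sum b_j^*Ub_j-U&=2\ii\rho_*\,(\Gamma_0+o(1))+O(\delta_*).
\label{eq:second}
\end{align}
Moreover $\Im\Gamma=m\Theta$ is $O(\rho_*^2)$ on this block, so
$Q=\Gamma_0^{-1}$ is selfadjoint. By \eqref{eq:Sigma}, for any constant
matrix $Z$,
\begin{equation}\label{eq:taylor}
\cE(Q-\ii\theta+\theta^2Z)=\theta^2\,\Gamma_0
\Bigl(\sum b_j^*Zb_j-Z-\Gamma_0\Bigr)\Gamma_0+O(\theta^3).
\end{equation}

Take $\theta=\rho_*m^{-c}$ with a small rational $c>0$. For
$d\notin\{\frac13,\frac12\}$ we construct an $X$ as in Lemma
\ref{lem:test}. Since $\lambda_*\theta=m^{1-c}$, this contradicts the
last statement in \eqref{eq:Sigma}. Recall that $\rho_*=m^{(1-d)/2}$,
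$\delta_*=m^d$ and $\lambda_*=\rho_*\delta_*$.

\emph{Case $0<d<\frac13$.} Here $\theta^2=O(\lambda_*)$, and we take
$X=Q-\ii\theta$.

\emph{Case $\frac13<d<\frac12$.} Here $\delta_*=o(\rho_*)$. Divide
\eqref{eq:second} by $2\ii\rho_*$. The range of a linear map on matrices
is closed, so $\Gamma_0=\sum b_j^*Zb_j-Z$ for a constant $Z$. Since
$\theta^3=O(\lambda_*)$, we can take $X=Q-\ii\theta+\theta^2Z$ by
\eqref{eq:taylor}.

\emph{Case $\frac12<d<1$.} Here $\delta_*^{1/2}=o(\rho_*)$. In the same
way, \eqref{eq:first} gives a constant $Z$ with $A_j'=[Z,b_j]$ for all
$j\ge1$. Define $Z'$ by $Z'Q-QZ=1$. As $b_j=A_j'Q$, we get
$ZA_j'=A_j'Z'$ for $j\ge1$. From $A_0'=-\Gamma_0-\sum A_j'QA_j'$ it
follows that also
$$ZA_0'-A_0'Z'=\Gamma_0^2-\sum A_j'^2=0 .$$
Hence $X=e^{-\ii\theta Z'}Qe^{\ii\theta Z}=Q-\ii\theta+O(\theta^2)$
satisfies $\cE(X)=e^{-\ii\theta Z}\cE(Q)e^{\ii\theta Z'}=0$.
\end{proof}

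\subsection{The number $12\kappa$ is an integer}

Let $X\mapsto X^\gamma$ be the $\CC$-linear automorphism of the field of
Puiseux series which sends $m^a$ to $e^{24\pi\ii a}m^a$. By Lemma
\ref{lem:four} it fixes $\delta^{1/2}$, and it fixes $m^{1/2}$. For
bounded $X$ we have $X^\gamma-X=o(1)$. So \eqref{eq:frame} and
\eqref{eq:shape} give
$$C^\gamma-C=o(1)\delta^{1/2},\qquad
\ff_j^\gamma-\ff_j=o(1)\delta^{1/2},\qquad
\nu^\gamma-\nu=\delta^{1/2}o(1)\delta^{1/2}.$$
Now $\sum\beta_j^*\beta_j^\gamma=P_J+\nu^*+\nu^\gamma+
\sum\ff_j^*\ff_j^\gamma$, and there are analogous formulas with $\gamma$
on both factors or on neither. Comparing them with \eqref{eq:frame}, we
see that both
\begin{equation}\label{eq:almost}
C^*C^\gamma+\sum\beta_j^*\beta_j^\gamma\quad\text{and}\quad
(C^\gamma)^*C^\gamma+\sum(\beta_j^\gamma)^*\beta_j^\gamma
\quad\text{equal}\quad1+\delta^{1/2}o(1)\delta^{1/2}.
\end{equation}
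In particular $\sum(\beta_j^\gamma)^*\beta_j^\gamma\le1-c\delta$ for
some $c>0$. By telescoping,
$\sum_\omega(\beta_\omega^\gamma)^*\delta\beta_\omega^\gamma$ is
bounded, and so is $\sum_\omega\beta_\omega^*\delta\beta_\omega$.

Eq.~\eqref{eq:mde} contains no adjoints, so we can apply $\gamma$ to it.
Lemma \ref{lem:fock} then shows that $R'=(\ii-\tilde S^\gamma)^{-1}$
exists, and that
$\cR'\colon\xi\mapsto R'(F^\gamma\xi\otimes e_\emptyset)$ equals
$\sum_\omega C^\gamma\beta_\omega^\gamma\otimes e_\omega$. Telescoping
with \eqref{eq:almost} and using the Cauchy--Schwarz inequality, we get
$$\cR^*\cR'=1+\sum_\omega\beta_\omega^*\,
\delta^{1/2}o(1)\delta^{1/2}\,\beta_\omega^\gamma=1+o(1),$$
and likewise $\cR'^*\cR'=1+o(1)$. Thus $\cR'-\cR\to0$. Since
$M^\gamma-M\to0$, this says $\|R'-R\|_2^2=o(m)$.

Take $i,k$ as in \eqref{eq:tight}. The $(i,k)$ entry of
$(\tilde S^\gamma)^{-1}-\tilde S^{-1}$ is
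$(e^{24\pi\ii\kappa}-1)\,m^\kappa(S^{-1})_{ik}$. Lemma \ref{lem:compare}
gives $12\kappa\in\ZZ$.

\subsection{The bound $12\kappa\ge8$}

By Lemma \ref{lem:limit}, the matrices $\hat Y=\hat S^{-1}$ and
$\hat S_{II}^{-1}$ contain only nonnegative powers of $m$, and the
entries of the latter are bounded operators. By \eqref{eq:offdiag} and
Lemma \ref{lem:four}, $\hat S_{IJ}$ contains only powers $m^a$ with
$a\ge\frac1{12}$. The formulas for a block inverse read
$$\hat Y_{IJ}=-\hat S_{II}^{-1}\hat S_{IJ}\hat Y_{JJ},\qquad
\hat Y_{II}=\hat S_{II}^{-1}+
\hat S_{II}^{-1}\hat S_{IJ}\hat Y_{JJ}\hat S_{JI}\hat S_{II}^{-1}.$$
Suppose that $\hat Y_{ik}=m^{h_i+h_k}(S^{-1})_{ik}$ is an unbounded
operator, and let $q\in\{0,1,2\}$ count how many of $i,k$ lie in $I$.
The formulas give $h_i+h_k\ge q/12$. Also $d_i+d_k\ge(2-q)/3$. Hence
$$a_i+a_k=h_i+h_k+\tfrac12+\tfrac14(d_i+d_k)\ge\tfrac23 .$$
If $v^*S^{-1}v$ is unbounded, there is such an entry for which rows
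$i,k$ of $v$ are nonzero. Then $\kappa\ge a_i+a_k\ge2/3$ by
\eqref{eq:lp}. This proves Theorem \ref{thm:sa}. \qed

\section{Appendix III: Centered pencils and polynomials}

\subsection{Proof of Theorem \ref{thm:centered}}\label{sec:centered}

A centered $p\times q$ pencil is a representation of the Kronecker
quiver with $r$ arrows, and we give it the slope $q/(p+q)$. We use three
standard facts \cite{Ki,Re}. Every representation has a filtration with
stable factors of non-increasing slope. Stable representations are
equivalent to balanced ones, so normal forms exist. Finally, the
semistable representations of slope $1/2$ form an abelian category of
finite length, closed under extensions, whose semisimple objects are
those equivalent to square balanced pencils.

\subsubsection*{Reduction to the square part}
Normalize a tall balanced block by $\sum A_j^*A_j=1/q$ and
$\sum A_jA_j^*=1/p$. Then $\sum A_jl_j$ is $q^{-1/2}$ times an isometry,
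while $\|\sum A_jl_j^*\|=p^{-1/2}<q^{-1/2}$. So the block has a bounded
left inverse. Hence the tall part of a normal form has a bounded left
inverse, and similarly the wide part has a bounded right inverse.
Bounded row and column operations now turn the normal form into the
direct sum of its wide part, its square part $T$, and its tall part.
Such operations preserve gaps and types. This settles the case $\ell=0$.

A square balanced block has quarter-circular singular values, because
\eqref{eq:mde} then has a scalar solution. So $T$ is invertible,
$\kappa=\kappa(T^{-1})\ge1$, and $H$ is of type $12\kappa$. Let $T$ have
$\ell=\ell(H)$ diagonal blocks. We must show that $2\kappa=\ell+1$.

\subsubsection*{The inequality $2\kappa\le\ell+1$}
We use the matrix version of the variational principle in \cite{KR},
together with a capacity bound in the manner of Gurvits \cite{Gu}.
Normalize the diagonal blocks so that $\sum A_jA_j^*=\sum A_j^*A_j=1$
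for each of them. Let $T_m$ arise from $T$ by multiplying block $(i,k)$
by $m^{(k-i)/2}$. Let $S_m$ be its selfadjoint version \eqref{eq:S},
with size $n$, coefficients $A_j$ and covariance $\eta$. For $X>0$ put
$$\Phi(X)=\tfrac12\Tr(X\eta(X))-\log\det X .$$
Clearly $\Phi(1)=n/2+O(m)$.

We claim that $\Phi\ge n/2$. For suitable orders of rows and columns,
$S_m$ is block upper triangular. Write $X=P^*P=QQ^*$, with $P$ and $Q$
block upper triangular for the row order and the column order,
respectively. Marking block diagonal parts by $\circ$, we have
$$\Tr(X\eta(X))=\sum\|PA_jQ\|_2^2\ge
\sum\|P^\circ A_j^\circ Q^\circ\|_2^2=\sum_{i,k}w_{ik}\,p_iq_k .$$
Here $(w_{ik})$ is doubly stochastic, and $p_i,q_k$ are the squared
singular values of $P^\circ,Q^\circ$. We have
$\prod p_i=\prod q_k=\det X$. So $t\ge1+\log t$ bounds the last sum from
below by $n+2\log\det X$, as claimed.

The function $\Phi(X)+m\Tr X$ has a minimizer, which satisfies
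$X^{-1}=m+\eta(X)$. By uniqueness in \eqref{eq:mde}, it equals $V(m)$.
Hence
$$N(mS_m^{-1})=m\Tr V(m)\le\Phi(1)+mn-n/2=O(m).$$
So block $(i,k)$ of $T^{-1}$ has growth exponent at most
$1+(k-i)/2\le(\ell+1)/2$.

\subsubsection*{The inequality $\ell\le2\kappa-1$}
Apply Appendix II to $T$ with $v=1$. Since $A_0=0$, uniqueness in
\eqref{eq:mde} gives $G=-G^*=-\ii V$. So $W=V^{-1}$, all $d_i$ equal
$1$, and $\Gamma=\ii$. By \eqref{eq:lp} and Lemma \ref{lem:limit}, all
levels lie in $[-\frac{\kappa-1}2,\frac{\kappa-1}2]$. By
\eqref{eq:shape},
$$M^{-1}\hat A_jM^{*-1}=\ii\beta_j=\ii b_j+O(m^{1/2}).$$
The $\ii b_j$ are selfadjoint and their squares sum to $1$, so $S^0$ is
semisimple. Moreover $P\hat S=S^0Q+O(m^{1/2})$ for Puiseux matrices
$P,Q\to1$.

Let $P'_{ik}$ be the coefficient of $m^{h_k-h_i}$ in $P_{ik}$, and let
$Q'_{ik}$ be the coefficient of $m^{h_i-h_k}$ in $Q_{ik}$. The constant
matrices $P'$ and $Q'$ are triangular for the row levels and the column
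levels, respectively, with identity diagonal blocks. Comparing the
coefficients of $m^{-h_i-h_k}$ gives
$$(P'S)_{ik}=(S^0Q')_{ik}\qquad\text{whenever }-h_k-h_i<\tfrac12 .$$
Group the levels into at most $2\kappa-1$ half-open intervals of length
$1/2$. Each of the resulting diagonal blocks of $S$ is then equivalent
to a direct summand of $S^0$, and so is semisimple. Thus $S$ has a
filtration with at most $2\kappa-1$ semisimple factors. Intersecting it
with the direct summand $T$ gives such a filtration of $T$. Hence $H$
has a normal form with at most $2\kappa-1$ square blocks. \qed

\subsection{Proof of Theorem \ref{thm:length}}

By linearization, $H\oplus1$ is a pencil $T$ up to multiplication by
units. If $H$ is a pencil we take $T=H$. Then $L(T)=L(H)$, and $H$ is of
type $12\kappa$ with $\kappa=\kappa(T^{-1})>1/2$. Apply Appendix II with
$v=1$. Since the weights respect \eqref{eq:S}, the pencil $T$ itself is
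block triangular by levels. Its block diagonal part is a direct sum of
square blocks, one for each pair of a level and a class. Let $L'$ be the
number of levels at which $T$ has a row in $J$. It is at most the size
of $T$.

We claim that $L'\le L(T)$. If a pencil has a polynomial inverse, then
its matrices $A_0^{-1}A_j$ are jointly nilpotent, so $A_1,\dots,A_r$
have a common kernel vector. By \eqref{eq:Sigma}, this does not happen
for any direct summand of $S^0_{JJ}$. So at least $L'$ diagonal blocks
of $T$ are not units. A block triangular matrix is a product of units
and of its diagonal blocks, padded by identities. This proves the claim.

It remains to show $\kappa\le L'$. By Lemma \ref{lem:limit}, the Schur
complement $T'=T_{JJ}-T_{JI}T_{II}^{-1}T_{IJ}$ is bounded and triangular
by levels. Its inverse is a corner of $T^{-1}$, and $T^{-1}$ is obtained
from it by bounded factors and a bounded summand. So some entry
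$(T'^{-1})_{ki}$ has growth exponent $\kappa$, and $\kappa=a_i+a_k$ by
\eqref{eq:tight}. Here $-h_k\le h_i$ are levels of $T'$.

Suppose that two consecutive levels of $T'$ between $-h_k$ and $h_i$
differ by more than $1$. Let $T''$ arise from $T'$ by deleting all
entries whose row lies below this jump and whose column lies above it.
Then $T''$ is invertible and $(T''^{-1})_{ki}=0$. Let $X,X'$ be the
selfadjoint versions of $T',T''$, multiplied on both sides by
$m^{-\ba}$. A deleted entry $(p,q)$ has
$-a_p-a_q\ge-h_p-h_q-1>0$, so $\|X-X'\|\to0$. Also
$\|(\ii-X)^{-1}\|_2^2=N(X^{-1})=O(m)$ by admissibility. By the resolvent
identity, Lemma \ref{lem:compare} applies with $\zeta=-1$, which is
absurd.

Therefore $h_i+h_k\le L'-1$, and
$\kappa=a_i+a_k\le h_i+h_k+1\le L'$. \qed

\end{document}
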